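\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}

\newcommand{\bdd}{\partial}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\spc}{\mathfrak{s}}
\newcommand{\spt}{\mathfrak{t}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[The $1$-handles of the $4$-sphere]{Generalized Property R and the $1$-handles of the $4$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Generalized Property R Conjecture predicts that a handle structure on $S^4$ without $1$-handles can be trivialized by slides and cancellations. Gompf and Scharlemann weakened it by allowing two further moves: adding a canceling Hopf pair, and adding a distant unknot. Because of the Andrews-Curtis problem, they expected the second move to be necessary once $1$-handles are allowed.

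We prove that it is necessary. There are infinitely many inequivalent handle structures on $S^4$, each with two $3$-handles, whose $1$-handles cannot be removed by any sequence of handle moves that does not create another $3$-handle.

The examples come from twisting one attaching circle along a torus. The obstruction is a one-parameter Seiberg-Witten invariant of the double of the $2$-skeleton. It vanishes when there are no $1$-handles, so the original conjecture remains open.
\end{abstract}

\maketitle

\section{Introduction: Review of Generalized Property R}

The subject begins with a theorem of Gabai \cite{Ga}:

\begin{thm}[Property R]
The unknot is the only knot in $S^3$ with a surgery that gives $S^1\times S^2$.
\end{thm}

The corresponding statement for links is \cite[Problem 1.82]{Ki}:

\begin{conj}[Generalized Property R]\label{conj:R}
If surgery on a framed $n$-component link in $S^3$ gives $\#_n(S^1\times S^2)$, then handle slides change the link into the $0$-framed unlink.
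\end{conj}

Such a link describes a homotopy $4$-sphere with no $1$-handles and $n$ $3$-handles. Gompf and Scharlemann \cite{GSc} (see also \cite{GST}) found links containing the square knot that violate Conjecture \ref{conj:R}, unless certain presentations of the trivial group are Andrews-Curtis trivial. They therefore proposed to allow two more moves. One may add or remove a \emph{canceling Hopf pair}, that is, a $1$-handle and a $2$-handle that cancel. One may also add a distant $0$-framed unknot, that is, a $2$-handle and a $3$-handle that cancel. By Cerf theory, every handle structure on $S^4$ can be trivialized if both moves are allowed.

A Hopf pair suffices for the links of \cite{GSc}, and the role of the distant unknot was left undecided there. Its authors observed that the unknot seems to be needed if the initial diagram may contain $1$-handles. Their evidence was again the Andrews-Curtis problem, applied to the handle structures of \cite{Go}. We will prove that it is needed, using different examples.

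\begin{defin}
A {\bf $2$-handlebody} is a compact connected oriented $4$-manifold with a handle structure that has no $3$- or $4$-handles. Two of these are {\bf $2$-equivalent} if they are related by isotopies, handle slides, and the creation or cancellation of pairs of handles of index at most two.
\end{defin}

For Kirby diagrams, this is the equivalence generated by slides and Hopf pairs.

\begin{thm}\label{thm:main}
There are $2$-handlebodies $W_n$, $n\in\zed$, all with the same numbers of handles, such that:
\begin{enumerate}
\item attaching two $3$-handles and a $4$-handle to $W_n$ gives $S^4$, so $W_n$ is diffeomorphic to $\natural_2(S^2\times D^2)$;
\item for all but finitely many $n$, $W_n$ is not $2$-equivalent to any handlebody without $1$-handles; and
\item the $W_n$ lie in infinitely many $2$-equivalence classes.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
There are handle structures on $S^4$ whose $1$-handles cannot be removed by handle moves unless a new $3$-handle is created along the way. In particular they cannot be trivialized by slides and cancellations, however many Hopf pairs are added.
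\end{cor}

\begin{proof}
Suppose that the $1$-handles could be removed from the structure in (1) without creating a $3$-handle. When a $2$-handle cancels a $3$-handle it is, after slides, attached along a distant $0$-framed unknot \cite[Proposition 5.1.9]{GS}. Omit each such cancellation and carry the unknot along. The result is a $2$-equivalence from $W_n$ to a handlebody without $1$-handles, which (2) rules out for large $|n|$.
\end{proof}

In high dimensions the $1$-handles of a simply connected manifold are removed by trading them for $3$-handles. The corollary says that new $3$-handles cannot always be avoided in dimension four, even in $S^4$. Casson showed that some contractible $4$-manifolds need $1$-handles (see \cite[Problem 4.18]{Ki}). Here the manifold needs none, so the obstruction must depend on the handle structure itself.

Much of the work following \cite{GSc} has been in the opposite direction. Meier and Zupan \cite{MZ} proved the weakened conjecture for two-component links containing a generalized square knot, and Diao \cite{Di} trivialized one family of their links using only distant unknots. Lidman, Oliveira-Smith and Zupan \cite{LOZ} disproved a homological version of Conjecture \ref{conj:R}, in which the surgered manifold is a different one. Beliakova and De Renzi \cite{BD} constructed quantum invariants with the aim of telling $2$-equivalence from diffeomorphism. They note that a multiplicative invariant can only succeed if it vanishes on $S^2\times D^2$.

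Our argument borrows several ideas. The surface bundle of Section \ref{sect:examples}, with its two Luttinger surgeries, is modeled on one of Lidman and Piccirillo \cite{LP}, which in turn follows \cite{FPS}. Twisting an attaching circle along a torus is the device of \cite{Go} and \cite[Section 5]{GSc}. Counting monopoles along a path of metrics is due to Ruberman \cite{Ru}. Morgan and Szab\'o \cite{MS} used such counts to compare the attaching and belt spheres in an $h$-cobordism, and Konno \cite{Ko} organized them by disjointness of surfaces. We apply them to the double of a $2$-handlebody.

We do not settle Conjecture \ref{conj:R}, nor Property 2R for the square knot. Proposition \ref{prop:invariant} shows that our invariant cannot do so.

\section{A genus two bundle and a family of handle structures on $S^4$}\label{sect:examples}

We write $\nu$ for an open tubular neighborhood. If a torus lies in a hypersurface of a $4$-manifold, we may cut along the hypersurface and reglue by the twist along the torus in the direction of a curve $\lambda$. This is the same as surgery on the torus with slope $m\pm\lambda$, where $m$ is its meridian.

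Let $F=F_1\cup F_2$ be a closed genus two surface, divided into punctured tori, with a standard pair of curves $a_i,b_i\subset F_i$. Let $d$ be a band sum of $b_1$ and $b_2$ that meets each $a_i$ once and, together with $b_1$ and $b_2$, bounds a pair of pants. By the classification of surfaces there are orientation-preserving diffeomorphisms $f,g$ of $F$ with
$$f:(a_1,b_1,a_2)\mapsto(a_1,d,b_2),\qquad g:(a_2,b_2,a_1)\mapsto(a_2,d,b_1),$$
where $f$ preserves the orientation of $a_1$ and $g$ that of $a_2$. In homology, $f_*b_1=b_1\pm b_2$ and $g_*b_2=b_2\pm b_1$.

Form $R$ from $F\times[0,1]\times[0,1]$ by the identifications
$$(p,x,0)\sim(g(p),x,1),\qquad (p,0,y)\sim(f(p),1,y)\quad\text{for }\tfrac13\le y\le\tfrac23.$$
This is an $F$-bundle over a punctured torus. It contains two tori and a properly embedded annulus, all disjoint:
$$T_1=a_1\times[0,1]\times\{\tfrac12\},\quad T_2=a_2\times\{\tfrac12\}\times[0,1],\quad A=b_1\times[0,1]\times\{\tfrac13\}.$$
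Frame each by pushing it off in the direction of the base. Let $\mu_i$ be the meridian of $T_i$, and let $\gamma_i$ be the push-off of a curve on $T_i$ that runs once around the base circle. Let $V$ be the result of surgery on both $T_i$ with slopes $\mu_i+\gamma_i$, and put
$$C=V-\nu A.$$
The part of $\bdd C$ that faces $A$ is a product $T\times I$, where $T$ is a torus. It has a basis $c,\mu$, where $c$ is the push-off of $b_1$ and $\mu$ is the meridian of $A$. We identify $T$ with the middle level of this product.

\begin{lemma}\label{lemma:homology}
The group $H_1(C)$ is infinite cyclic, generated by $\mu$, and $c=\epsilon\mu$ in it for some $\epsilon=\pm1$. The group $H_2(C)$ is free, with basis $F$ and $T$.
\end{lemma}

\begin{proof}
The first homology of $R-(T_1\cup T_2\cup A)$ is generated by the $\gamma_i$, the three meridians, and the homology of the fiber over $(\frac14,\frac5{12})$. A class $e\in H_1(F)$, placed in a fiber on the other side of $T_2$, $T_1$ or $A$, represents respectively
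$$u(e)=e\pm(e\cdot a_2)\mu_2,\quad v(e)=e\pm(e\cdot a_1)\mu_1,\quad w(e)=e\pm(e\cdot b_1)\mu.$$
The identifications give $e=u(f_*e)$ and $w(e)=v(g_*e)$.

In the first relation, $e=b_1$ gives $u(b_2)=0$, so $\mu_2=\pm b_2$. Then $e=a_2$ gives $a_2=0$. Since $f_*b_2$ is a combination of $a_1,a_2,b_2$, the choice $e=b_2$ shows that $b_2$ is a multiple of $a_1$.

In the second relation, $e=b_2$ gives $v(b_1)=0$, so $\mu_1=\pm b_1$. Then $e=a_1$ gives $a_1=\pm\mu$. Since $g_*b_1$ is $\pm a_1$ plus a combination of $a_2$ and $b_1$, the choice $e=b_1$ gives $b_1=\pm a_1$.

The surgeries make $\gamma_i=-\mu_i$. Hence $\mu$ generates $H_1(C)$, $c=\pm\mu$, and $H_1(V)=0$. As $\bdd V$ is connected and $\chi(V)=2$, duality gives $H_3(V)=0$ and $H_2(V)=\zed$. The bundle $R$ has a section missing $T_1\cup T_2$, because $F-(a_1\cup a_2)$ is connected. So $F$ generates $H_2(V)$. A fiber can be chosen disjoint from $A$, so the map $H_2(V)\to H_0(A)$ is zero in the exact sequence
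$$0\to H_1(A)\to H_2(C)\to H_2(V)\to H_0(A)\to H_1(C)\to 0.$$
The image of $H_1(A)$ is generated by $T$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lemma:2handlebody}
The manifold $C$ has the structure of a $2$-handlebody.
\end{lemma}

\begin{proof}
Slide $A$ down to the level $y=\frac16$. Let $C_0$ be obtained from $R-\nu A$ by the surgery on $T_2$ alone. Let $Y$ be the mapping torus of $g$ with a neighborhood of $b_1\times\{\frac16\}$ removed, and regard $F$ as its fiber at height $\frac12$.

The surgery amounts to regluing along $Y\times\{\frac12\}$ by a twist $\rho$ along the torus $a_2\times S^1$. So $C_0$ is $Y\times[0,1]$ with a collar of $F$ at one end glued to a collar of $\rho(F)$ at the other. It therefore collapses to the polyhedron made of $Y$ and a cylinder $F\times[0,1]$ whose ends are attached along $F$ and $\rho(F)$. The torus $T_1$ is the part $a_1\times[0,1]$ of this cylinder.

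The surface $\rho(F)$ is obtained from $F$ by replacing a neighborhood of $a_2$ with an annulus that spirals once around the mapping torus. Since $a_2$ is non-separating, $Y-(F\cup\rho(F))$ is connected. It contains $\bdd Y$. Triangulate everything. Starting from $\bdd Y$, collapse all $3$-simplices of $Y$, using only faces not in $F\cup\rho(F)$. A triangle in $\rho(F)-F$ is now a free face of the cylinder. Starting there, collapse all $3$-simplices of the cylinder, using only faces not in $T_1$. This is possible because $a_1$ is non-separating.

Thus $C_0$ is a regular neighborhood of a $2$-complex containing $T_1$. So it is built from $T_1\times D^2$ by attaching handles of index at most two. The surgery on $T_1$ replaces this $T^2\times D^2$ by another one, which is again a $2$-handlebody.
\end{proof}

Next we find a second filling of $\bdd C$. Let $G_{00},G_{10},G_{01},G_{11}$ be the handlebodies bounded by $F$ that have meridian systems
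$$(a_1,a_2),\quad(a_1,b_2),\quad(b_1,a_2),\quad(b_1,b_2).$$
The curve $d$ is also a meridian of $G_{11}$. Hence $f$ extends to maps $G_{0j}\to G_{1j}$, and $g$ to maps $G_{i0}\to G_{i1}$. So $\bdd R$ bounds a handlebody bundle $U$ over the circle, with fiber $G_{i0}$ over the arc $\{i\}\times[0,\frac13]$ and fiber $G_{i1}$ over the arc $\{i\}\times[\frac23,1]$.

Both ends of $A$ lie on the fiber $F_*$ over $(0,\frac13)$. They are the curves $k=b_1$ and $k'=f^{-1}(b_1)$. These two curves and $a_2$ bound a pair of pants in $F_*$, the preimage under $f$ of the one used above. Cap it off with a meridian disk for $a_2$ and push it into $G_{00}$. This gives an annulus $A'$ with boundary $k\cup k'$, which we keep disjoint from a parallel meridian disk $D$ for $a_2$. Since $k-k'=\pm a_2$ in homology, $T_3=A\cup A'$ is a torus. Put $U'=U-\nu A'$.

Each of $\bdd C$ and $\bdd U'$ is the union of $\bdd R-\nu(k\cup k')$ and a copy of $T\times I$. Both annuli give $k$ and $k'$ the framing of the fiber, so the identity on the first part extends to a diffeomorphism $\bdd U'\to\bdd C$. Call such an extension a \emph{gluing}. Composing a gluing with a twist along $T$ gives another gluing.

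Let $F'\subset\bdd U'$ be the union of $F_*-\nu(k\cup k')$ and two parallel copies of $A'$ in $G_{00}$. It is a connected surface of genus two. From now on $F$ also denotes a fiber of $\bdd R$ near $F_*$, disjoint from $F'$ and from $T\times I$. Note that $F$ and $F'$ cobound a submanifold of $\bdd U'$, which contains one of the two halves into which $F'$ cuts $T\times I$. So they are homologous.

An arc from $k$ to $k'$ in the pair of pants and its pushed-in copy in $A'$ cobound a disk in $G_{00}$. This gives a disk $\Delta\subset U'$ whose boundary is a curve $J\subset F'$. The curve $J$ crosses $T$ exactly once and is non-separating in $F'$. The framing that $\Delta$ gives it is the framing from $F'$.

\begin{lemma}\label{lemma:top}
$U'-\nu\Delta\cong\natural_2(S^1\times B^3)$.
\end{lemma}

\begin{proof}
Boundary-compressing $A'$ along $\Delta$ gives a disk parallel to $D$, so $U'-\nu\Delta\cong U-\nu D$. The monodromy of $U$ on $G=G_{00}$ is $\varphi=(gf)^{-1}fg$ or its inverse. We have $\varphi(a_2)=(gf)^{-1}(b_2)$ and $a_2=(gf)^{-1}(d)$. So $D$ and its image $D^\dagger$ under the monodromy form a complete system of meridian disks for $G$.

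Now $U-\nu D$ is obtained from $G\times I$ by attaching $(G-\nu D)\times I$ along both ends. As $G-\nu D$ is a solid torus, this adds a $1$-handle and a $2$-handle. The $2$-handle runs along the core of $G-\nu D$ at one end of $G\times I$ and along the core of $G-\nu D^\dagger$ at the other. It therefore meets the sphere $\bdd(D^\dagger\times I)$ exactly once, and cancels one of the three $1$-handles.
\end{proof}

Let $J^\flat\subset F$ be a parallel copy of $k$. It represents $c\in H_1(C)$. A twist along $T$ in the direction $\mu$ changes the class of $J$ by $\pm\mu$. So we may fix a gluing for which $J$ is homologous to $J^\flat$ in $C$, and regard $F'$ and $J$ as lying in $\bdd C$. Let $\tau$ be the twist of $\bdd C$ along $T$ in the direction
$$\ell=c-\epsilon\mu,$$
which is null-homologous in $C$. Put $J_n=\tau^n(J)$ and $F'_n=\tau^n(F')$.

\begin{defin}
Fix a $2$-handlebody structure on $C$. Let $W_n$ be obtained from it by attaching a $2$-handle along $J_n$, with the framing given by $F'_n$.
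\end{defin}

By Lemma \ref{lemma:top}, adding two $3$-handles and a $4$-handle to $W_n$ gives the closed manifold $X_n=C\cup_{\tau^n}U'$.

\begin{prop}\label{prop:sphere}
Each $X_n$ is diffeomorphic to $S^4$.
\end{prop}

\begin{proof}
Let $X=R\cup U$. If $C$ and $U'$ are glued only along $\bdd R-\nu(k\cup k')$, the result is $(V\cup U)-\nu T_3$. Identifying the two copies of $T\times I$ amounts to filling with $T^2\times D^2$. So $X_n$ is obtained from $X$ by surgeries on $T_1$, $T_2$ and $T_3$. About the surgeries on $T_1$ and $T_3$ we will only use that
$$H_1(X_n)=H_1(C)/\langle J_n\rangle=0.$$

There are two disjoint closed hypersurfaces in $X$:
\begin{align*}
Y_0&=G_{00}\cup(F\times[0,1]\times\{0\})\cup G_{10},\\
Y_1&=G_{00}\cup(F\times\{0\}\times[\tfrac13,\tfrac23])\cup G_{01}.
\end{align*}
The meridian disks for $a_2$ in $G_{00}$ and $G_{01}$, with the annulus between them, form a sphere $S\subset Y_1$ that misses $T_1\cup T_3$.

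\medskip

{\bf Claim:} The surgery on $T_2$ can be replaced by surgery on $S$ and surgery on a circle $\gamma$ that meets $Y_0$ once. Both are disjoint from $T_1\cup T_3$.

\medskip

\noindent{\em Proof of Claim.} (Compare \cite{IM}, \cite{BS}.) Let $\gamma\subset\bdd\nu T_2$ have slope $\mu_2+\gamma_2$ and meet $Y_0$ once. The trace of the surgery is a $5$-dimensional round $2$-handle, which is the union of a $2$-handle and a $3$-handle. The $2$-handle is attached along $\gamma$, and its core provides a framed compressing disk for $T_2$. The $3$-handle is attached along the sphere obtained by compressing $T_2$ with this disk.

There is a second compressing disk: the union of $a_2\times[0,\frac12]\times\{0\}$ and a meridian disk of $G_{00}$. It is framed, since it lies in the hypersurface $Y_0$, which is transverse to $T_2$. The two disks meet in a single boundary point. So the two compressions give spheres that are isotopic in a neighborhood of $T_2$ and the disks \cite[Section 2.3]{FQ}.

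The second sphere misses $Y_0$. It is the product of $a_2$ with an arc of the base, capped by two meridian disks. Moving that arc to the edge $x=0$ carries the sphere to $S$. This isotopy avoids $Y_0$. It also avoids $T_1\cup T_3$, because $a_2$ misses $a_1\cup b_1$ and $D$ misses $A'$. This proves the claim.

\medskip

To perform the surgery on $S$, cut along $Y_1$, attach a $3$-handle to each side along $S$, and reglue. Cut along $Y_0$ as well, and let $Q$ be the manifold obtained before regluing. The two $3$-handles, together with the neighborhoods of the disks for $a_2$ in the $G_{0j}$ and for $b_2$ in the $G_{1j}$, have the following effect. For every $y$, they attach $3$-dimensional $2$-handles to $F\times[0,1]\times\{y\}$ along $a_2\times\{0\}$ and $b_2\times\{1\}$. Since $a_2$ and $b_2$ meet once, this replaces $F_2\times[0,1]$ by $D^2\times[0,1]$, and so replaces $F$ by a torus. Thus
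$$Q=(T^2\times[0,1]^2)\cup(\Pi_0\times\{0,1\}\times[0,\tfrac13])\cup(\Pi_1\times\{0,1\}\times[\tfrac23,1]),$$
where $\Pi_0$ and $\Pi_1$ are solid tori with meridians $a_1$ and $b_1$.

Filling the two copies of $Y_0$ with $\Pi_0\times[0,1]$ and $\Pi_1\times[0,1]$ turns $Q$ into $S^3\times[0,1]$, where $S^3=\Pi_0\cup(T^2\times[\frac13,\frac23])\cup\Pi_1$. So $Q$ is $S^3\times[0,1]$ with neighborhoods of two circles removed. Apart from $A'$, the tori $T_1$ and $T_3$ appear in it as the product of $[0,1]$ with the Hopf link $(a_1\times\{\frac12\})\cup(b_1\times\{\frac13\})$.

The map that reglues the two ends $S^3$ preserves the first component and takes $k'$ to the second. The annulus $A'$ gives an isotopy from the second component $k$ to $k'$, missing the first. After absorbing this isotopy, $T_1\cup T_3$ is the mapping torus of the Hopf link under a map that preserves all orientations. The exterior of the Hopf link is $T^2\times I$, and the map acts trivially on its homology. So the exterior of $T_1\cup T_3$ in the mapping torus of $S^3$ is $T^3\times I$. The surgeries on $T_1$ and $T_3$ therefore change this mapping torus into a union $X'$ of two copies of $T^2\times D^2$. Such a union is $S^2\times T^2$ or the product of $S^1$ with a lens space (possibly $S^3$).

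We obtain $X_n$ from $X'$ by removing neighborhoods of two circles, identifying their boundaries to form $Y_0$, and performing surgery on $\gamma$. The identification is the effect of a $5$-dimensional round $1$-handle, that is, of a $1$-handle and a $2$-handle. Since $\gamma$ crosses $Y_0$ once, the $2$-handle along $\gamma$ cancels this $1$-handle. So $X_n$ is obtained from $X'$ by surgery on a single circle.

Since $H_1(X_n)=0$, this circle generates $H_1(X')$. Hence $X'=S^1\times S^3$ and the circle is isotopic to $S^1\times\{pt\}$. With either framing, the surgery gives $S^4$.
\end{proof}

The union of the $3$- and $4$-handles is a neighborhood of a wedge of two circles in $S^4$, and such a graph is unknotted. So $W_n\cong\natural_2(S^2\times D^2)$. This proves part (1) of Theorem \ref{thm:main}.

\section{The view from the double: an invariant of handle structures}\label{sect:invariant}

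Let $Z$ be a closed oriented $4$-manifold with a spin$^c$ structure $\spc$ such that $c_1(\spc)^2=8$. A \emph{parameter} for the Seiberg-Witten equations will mean a metric together with a self-dual perturbing form $\eta$ of $L^2$ norm less than $1$. The space of parameters is contractible. The curvature $\Omega$ of any connection on the determinant line satisfies
\begin{equation}\label{eq:curv}
\|\Omega^+\|^2-\|\Omega^-\|^2=4\pi^2c_1(\spc)^2,
\end{equation}
so no parameter admits a reducible solution.

Call an embedded sphere or torus $\Sigma\subset Z$ \emph{good} if it has trivial normal bundle and $\langle c_1(\spc),\Sigma\rangle\ne0$. A \emph{neck} of length $L$ around $\Sigma$ is a collar of the boundary of a tubular neighborhood that is isometric to $\Sigma\times S^1\times[0,L]$. Here $\Sigma$ has constant curvature and unit area, and $S^1$ has unit length. We take $\eta$ to vanish on necks.

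We recall an estimate of Kronheimer and Mrowka \cite{KM1}. Let $s_-$ be the negative part of the scalar curvature. For any solution, the Weitzenb\"ock formula bounds $\|\Omega^+\|$ by a universal constant times $1+\|s_-\|$. With \eqref{eq:curv} this gives
\begin{equation}\label{eq:bound}
\|\Omega\|^2\le\kappa\,(1+\|s_-\|^2)
\end{equation}
for a universal constant $\kappa$. A neck of length $L$ around a good surface forces $\|\Omega\|^2\ge4\pi^2L$. Call a parameter \emph{$\Sigma$-long} if it has such a neck with $4\pi^2L>\kappa(1+\|s_-\|^2)$. It then has no solutions.

\begin{lemma}\label{lemma:long}
Suppose that $\Sigma$ and $\Sigma'$ are good surfaces that are isotopic, or can be made disjoint by an isotopy. Then any $\Sigma$-long parameter is joined to any $\Sigma'$-long parameter by a path of parameters without solutions.
\end{lemma}

\begin{proof}
Lengthening a neck around a good surface does not change $\|s_-\|$. So two long parameters that share a neck are joined by such a path: lengthen the neck enough, and then interpolate away from it. An ambient isotopy also carries a long parameter through long parameters. A surface is disjoint from a parallel copy of itself, so we may assume that the two given necks are disjoint. Then there is a parameter that has both necks and is long for both surfaces.
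\end{proof}

Now let $W$ be a $2$-handlebody diffeomorphic to $\natural_2(S^2\times D^2)$, and let $Z=DW$ be its double. Then $\chi(Z)=6$ and $\sigma(Z)=0$, so the expected dimension for $\spc$ is $-1$. Fix a homology orientation. A generic path between two parameters without solutions carries finitely many solutions. Their signed count depends only on the endpoints, and it is additive under composition of paths \cite{Ru}.

The cocore of each $2$-handle of $W$ doubles to a sphere in $Z$, which we call a \emph{belt sphere}. The belt spheres are disjoint, and they span the kernel of the map $H_2(Z;\R)\to H_2(W\times I;\R)$. This kernel is a maximal isotropic subspace. Since $c_1(\spc)^2\neq0$, the class $c_1(\spc)$ cannot vanish on it, so some belt sphere is good. The spheres in $\bdd W=\#_2(S^1\times S^2)$ also span a maximal isotropic subspace, so one of these is good too.

\begin{defin}
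Let $I(W,\spc)$ be the count along a path from a parameter that is long for a good belt sphere to one that is long for a good surface in $\bdd W\subset DW$. Put
$$\|W\|=\sum_{c_1(\spc)^2=8}|I(W,\spc)|.$$
\end{defin}

Any two surfaces in $\bdd W$ can be pushed to different levels of a collar. So by Lemma \ref{lemma:long}, the choices do not matter.

\begin{prop}\label{prop:invariant}
The number $\|W\|$ is finite and depends only on the $2$-equivalence class of $W$. It is zero if $W$ has no $1$-handles.
\end{prop}

\begin{proof}
The length required of a neck does not depend on $\spc$. Choose one parameter with long necks around all the belt spheres, and another with long necks around two disjoint spheres that generate $H_2(\bdd W)$. A single generic path between them serves for every $\spc$. By \eqref{eq:bound}, only finitely many $\spc$ have solutions along it.

Each elementary move of a $2$-equivalence comes with a diffeomorphism, which we double. Isotopies, and moves of $0$- and $1$-handles, change the cocores of the $2$-handles only by isotopy. Creating a Hopf pair adds a cocore disjoint from the others. A slide of one $2$-handle over another replaces one cocore by its band sum with a parallel copy of another, and the band can be chosen to miss the old cocores. In every case the new belt spheres can be made disjoint from the old ones. By Lemma \ref{lemma:long}, $|I(W,\spc)|$ is unchanged.

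Suppose that $W$ has no $1$-handles. It then consists of a $0$-handle and two $2$-handles, attached along a link $K_1\cup K_2$. Since $W$ embeds in $S^4$, the cores of the $2$-handles show that each $K_i$ is slice. Push a slice disk for $K_i$ into the $0$-handle and join it to the core of the $i$th handle. This gives a sphere $S_i$ of square zero in the interior of $W$. It misses $\bdd W$, and it misses the belt sphere $\beta_j$ of the other handle.

At least one $S_i$ and at least one $\beta_j$ are good. If we can take $i\ne j$, then Lemma \ref{lemma:long}, applied first to $\beta_j$ and $S_i$ and then to $S_i$ and a good surface in $\bdd W$, gives $I(W,\spc)=0$. Otherwise we may assume that $S_1$ and $\beta_1$ are good while $S_2$ and $\beta_2$ are not. Slide the second handle over the first. The new spheres have classes $S_1$, $S_2+S_1$, $\beta_1-\beta_2$ and $\beta_2$. The second and third of these are good, so the previous case applies.
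\end{proof}

\section{Stretching along two genus two surfaces}\label{sect:moment}

In this section we express $I(W_n,\spc)$ in terms of the ordinary Seiberg-Witten invariants of a closed manifold.

Let $M=DC$. Since $C$ is a $2$-handlebody, $H_1(M)=H_1(C)=\zed$. Also $\chi(M)=4$ and $\sigma(M)=0$, so $b^+(M)=2$. Let $\mathcal S$ be the set of spin$^c$ structures on $M$ with $c_1^2=8$ and $\langle c_1,F\rangle=2$. They have expected dimension zero. As in Section \ref{sect:invariant}, each has a good belt sphere. Hence
\begin{equation}\label{eq:zero}
\SW(M,\spc)=0\qquad\text{for all }\spc\in\mathcal S.
\end{equation}
The double $DW_n$ is obtained from $M$ by surgery on $J_n$. As $J_n$ generates $H_1(M)$, the spin$^c$ structures on the two manifolds correspond bijectively, and the correspondence preserves $c_1^2$. We use the same letter for both.

For an oriented curve $\gamma\subset M$ and a connection $\mathbb A$ on the determinant line, put
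$$h_\gamma=\frac1{4\pi i}\int_\gamma(\mathbb A-\mathbb A_0)\in\R/\zed,$$
where $\mathbb A_0$ is a fixed reference connection. This is gauge invariant.

We use two standard gluing theorems. The general theory, including families of metrics and orientations, is in \cite[Sections 24--27]{KM2}.

\medskip

\noindent{\bf (G1) Necks $F\times S^1$} \cite{MST}. Give $F\times S^1$ a product metric with $F$ hyperbolic, and the spin$^c$ structure pulled back from $F$ with degree $2$. The three-dimensional equations have exactly one solution. It is irreducible, nondegenerate and pulled back from $F$. Every nonconstant trajectory of finite energy has index at least two, since the index is even and proportional to the energy.

Cut a closed manifold along such hypersurfaces. Give the pieces cylindrical ends and generic parameters, at most one of which varies along a path. Then in moduli spaces of dimension at most one, no trajectory breaks off as the necks lengthen. For long necks, the zero-dimensional moduli spaces are the products of the zero-dimensional moduli spaces of the pieces. Signs multiply, up to one overall sign.

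\medskip

\noindent{\bf (G2) Surgery on a circle} (\cite[Proposition 2.2]{OS}, \cite{Ni}; for families see \cite{Qi}). Let $\gamma$ generate $H_1(M)$. Give $\nu\gamma=S^1\times B^3$, and the $D^2\times S^2$ that replaces it, unperturbed metrics of positive scalar curvature with a long product collar. The solutions on the first piece form the circle of flat connections, and the only solution on the second is one point of this circle. Consequently there is a constant $\theta$ with the following property. For a generic path of parameters on $M$ that have this form near $\gamma$, the solutions on the surgered manifold correspond to the solutions on $M$ with $h_\gamma=\theta$. The signs agree, up to one overall sign.

\medskip

The compactness theorem behind both statements applies when several necks are lengthened at independent rates. These may include necks around good surfaces, whose cross-sections carry no solution. In particular, if there is no solution in the limit, then there is none once all the necks are long enough.

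Let $N$ be the complement of a fiber in the genus two Lefschetz fibration on $K3\#2\overline{\mathbb{CP}}{}^2$. It is simply connected. By the \emph{canonical} spin$^c$ structure of a symplectic manifold we mean the one associated with the symplectic form, conjugated if necessary so that $c_1$ is the canonical class. Put
$$E=M-\nu(F\cup F'_n),\qquad M^\sharp=E\cup N\cup N,$$
so that $M^\sharp$ is a double fiber sum. Call a spin$^c$ structure on $M^\sharp$ \emph{admissible} if it has expected dimension zero and is canonical on both copies of $N$.

Since $F$ and $F'_n$ are homologous, two spin$^c$ structures on $M$ that agree on $E$ differ by a multiple of the dual of $F$. If they have degree $2$ on $F$ and are distinct, they have different values of $c_1^2$. So each admissible structure agrees on $E$ with exactly one $\spc\in\mathcal S$.

Push $J_n$ and $J^\flat$ out to $\bdd E$. Choose a surface in $E$ with boundary $J_n-J^\flat$, and close it up in the two copies of $N$ to get a class $\Xi\in H_2(M^\sharp)$. For $\spc\in\mathcal S$ define
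$$m_n(\spc)=\frac12\sum_{\spt}\SW(M^\sharp,\spt)\,\langle c_1(\spt),\Xi\rangle,$$
summing over the admissible $\spt$ that agree with $\spc$ on $E$.

\begin{prop}\label{prop:moment}
For each $\spc\in\mathcal S$ there is an integer $r(\spc)$, independent of $n$, such that for any choice of $\Xi$,
$$\pm I(W_n,\spc)=r(\spc)\pm m_n(\spc).$$
\end{prop}

\begin{proof}
Give $F\times D^2$, $F'_n\times D^2$, $N$ and $E$ cylindrical ends and generic parameters with small perturbations. The parameter on $F\times D^2$ is chosen once for all $n$. The one on $F'_n\times D^2$ has the form in (G2) near $J_n$. Let $\mathcal D$, $\mathcal D'$, $\mathcal N$ and $\mathcal E$ be the finite sets of index zero solutions on the four pieces. Here we use the canonical structure on $N$, and the restriction of $\spc$ on the others. Write $\#$ for the signed count.

Apply (G1) to the Lefschetz fibration. Its canonical structure has invariant $\pm1$ by \cite{Ta1}, so $\#\mathcal N$, $\#\mathcal D$ and $\#\mathcal D'$ are all $\pm1$. Now (G1) and \eqref{eq:zero} give
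$$\#\mathcal E=0.$$

Write $h$ and $h^\flat$ for the functions $h_\gamma$ of $J_n$ and $J^\flat$. By genericity $h\neq\theta$ on $\mathcal D'$. Choose a value $\theta^\flat$ that $h^\flat$ does not take on $\mathcal D$.

Take a generic path of parameters on $M$, all of the form in (G2) near $J_n$. It starts at a parameter that is long for a good belt sphere of $C$. It ends at the parameter obtained by joining the three pieces with long necks. The solutions along the path form a compact oriented $1$-manifold $\mathcal M$ with
$$\bdd\mathcal M=\mathcal E\times\mathcal D\times\mathcal D'.$$
Let $\deg h$ and $\deg h^\flat$ be the signed counts of the points of $\mathcal M$ at which $h=\theta$ and $h^\flat=\theta^\flat$, respectively.

\medskip

{\em Step 1: $I(W_n,\spc)=\pm\deg h$.} A belt sphere of $C$ is also one of $W_n$. By (G2), $\pm\deg h$ is the count on $DW_n$ along the corresponding path. It remains to continue that path to a parameter that is long for a good surface in $\bdd W_n$.

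Compress $F'_n$ along $J_n$, using the $2$-handle. The result is a torus $\Sigma\subset\bdd W_n$ with $\langle c_1(\spc),\Sigma\rangle=2$, so it is good. It lies in the piece obtained from $F'_n\times D^2$ by the surgery. Continue the path by changing the parameter only on this piece, until the piece has a neck around $\Sigma$ so long that it carries no solutions of index at most zero. By compactness, when the necks $F\times S^1$ are long we can then lengthen the neck around $\Sigma$ until the parameter is $\Sigma$-long, without meeting any solution.

By (G1), the count along the continuation is the product of $\#\mathcal E$, $\#\mathcal D$ and a count on the surgered piece. All these products do belong to $\spc$, since they agree with it on $E$ and have the same expected dimension. As $\#\mathcal E=0$, the continuation contributes nothing.

\medskip

{\em Step 2: $\deg h^\flat$ does not depend on $n$.} Consider the paths for two values of $n$. By Lemma \ref{lemma:long}, their starting points are joined by parameters without solutions. Their endpoints agree on $F\times D^2$. Join the endpoints by a generic path that is constant on this piece. When the neck around $F$ is long, (G1) shows that every solution along this path is close on $F\times D^2$ to a member of $\mathcal D$. So none has $h^\flat=\theta^\flat$.

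We now have a loop of parameters. It bounds a disk, over which there are no reducible solutions. Hence the solutions along the loop bound a compact oriented surface, and the total degree of $h^\flat$ on them is zero. So the two degrees agree. Call their common value $r(\spc)$.

\medskip

{\em Step 3: $\deg h-\deg h^\flat=\pm m_n(\spc)$.} Let $\{\,\cdot\,\}$ denote the fractional part. Then
$$\deg h=\int_{\mathcal M}dh-\sum_{z\in\bdd\mathcal M}\sgn(z)\,\{h(z)-\theta\},$$
and similarly for $h^\flat$. Extend the chosen surface in $E$ by annuli to a surface $\Xi_M\subset M$ with boundary $J_n-J^\flat$. By Stokes' theorem, $\frac1{4\pi i}\int_{\Xi_M}\Omega$ is, up to a constant, a real-valued lift of $h-h^\flat$. Therefore
$$\deg h-\deg h^\flat=\sum_{z\in\bdd\mathcal M}\sgn(z)\Big(\frac1{4\pi i}\int_{\Xi_M}\Omega-\{h-\theta\}+\{h^\flat-\theta^\flat\}\Big)(z).$$

Let the necks lengthen. The solutions converge exponentially along them to the model solution of (G1), whose curvature vanishes on the cylinders over $J_n$ and $J^\flat$. So at $z=(e,\delta,\delta')$ the bracket tends to a sum
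$$w(e)+w_1(\delta)+w_2(\delta'),$$
where $w(e)$ is the integral of $\Omega/4\pi i$ over the part of the surface in $E$, including its cylindrical ends. Because $\#\mathcal E=0$, the terms $w_1$ and $w_2$ contribute nothing to the sum. Thus
$$\deg h-\deg h^\flat=\pm\sum_{e\in\mathcal E}\sgn(e)\,w(e).$$

On $M^\sharp$, the solutions counted in $m_n(\spc)$ form the set $\mathcal E\times\mathcal N\times\mathcal N$. For each of them, $-\frac12\langle c_1(\spt),\Xi\rangle$ is the integral of $\Omega/4\pi i$ over $\Xi$. This is $w(e)$ plus terms depending only on the two members of $\mathcal N$. These terms drop out for the same reason, so $m_n(\spc)$ is the same sum up to sign.
\end{proof}

\section{Why Hopf pairs cannot help}\label{sect:growth}

It remains to show that the numbers $m_n(\spc)$ grow with $n$. To do this we twist the two halves of the double independently.

Let $T_-$ and $T_+$ be parallel copies of $T$ on the two sides of $\bdd C\subset M$, with $T_-$ in $C$. Place them beyond $\nu(F\cup F')$, and give them parallel meridians $m_\pm$. Let $M_{p,q}$ be the result of surgery on them with slopes $m_-+p\ell$ and $m_++q\ell$. This amounts to regluing by $\tau^p$ and $\tau^q$ along two parallel copies of $\bdd C$. So $M_{p,q}\cong M_{p+q,0}$, by a diffeomorphism preserving $F$. For the appropriate orientation of the meridians,
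$$(M_{n,-n},F,F',J^\flat,J)\cong(M,F,F'_n,J^\flat,J_n).$$

\begin{lemma}\label{lemma:linear}
The sum of the invariants $\SW(M_{p,q},\spc)$, over all $\spc$ with $c_1^2=8$ and $\langle c_1,F\rangle=2$, is $\pm(p+q)$.
\end{lemma}

\begin{proof}
We may take $q=0$. Let $M_\infty$ be the result of surgery on $T\subset M$ with slope $\ell$. By Lemma \ref{lemma:homology}, $T$ is primitive in $H_2(M)$, so its meridian is null-homologous in its complement. So is $\ell$. Hence $M_\infty$ and all the $M_{p,0}$ have $H_1=\zed$, $b_2=4$ and $b^+=2$.

The formula of Morgan, Mrowka and Szab\'o \cite{MMS} says that, when summed over the extensions of a given spin$^c$ structure on the complement of the torus, the invariants of the fillings depend linearly on the slope. Thus the sum for $M_{p,0}$ is the sum for $M$ plus $\pm p$ times the sum for $M_\infty$. The sum for $M$ vanishes by \eqref{eq:zero}. We show that the sum for $M_\infty$ is $\pm1$.

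The manifold $M-\nu T$ is the complement of the torus $DA$ in $DV$. So $M_\infty$ is obtained from the surface bundle $DR$ by surgery on five disjoint tori: $T_1$, $T_2$, their mirror images, and $DA$. Isotope $f$ and $g$ to preserve area, keeping $a_1$ and $a_2$ respectively invariant. The sum of the area forms of the fiber and the base is then a symplectic form on $DR$. The five tori and their push-offs in the direction of the base are Lagrangian. Each slope is the meridian plus or minus a Lagrangian push-off; for $DA$ this holds because $\ell=-\epsilon(\mu-\epsilon c)$. So all five are Luttinger surgeries \cite{ADK}.

Hence $M_\infty$ has a symplectic form $\omega$ for which $F$ is symplectic and the core $T'$ of the last surgery is Lagrangian. Its canonical class $K$ has $K^2=8$ and $K\cdot F=2$, and the canonical structure has invariant $\pm1$ \cite{Ta1}.

Let $K'$ be any basic class with $K'^2=8$ and $K'\cdot F=2$. The torus $T'$ is rationally essential, since its meridian $\ell$ is null-homologous in its complement. The adjunction inequality gives $K'\cdot T'=K\cdot T'=0$. The classes $F$ and $T'$ are independent, because $\omega$ vanishes on $T'$ but not on $F$. So they span a maximal isotropic subspace, and it contains $K'-K$. The equation $K'^2=K^2$ shows that $K'-K$ is a multiple of $T'$, so $K'\cdot\omega=K\cdot\omega$. By Taubes' theorem \cite{Ta1}, the canonical structure is the only one with nonzero invariant that satisfies this equation.
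\end{proof}

\begin{prop}\label{prop:growth}
There is a constant $c_0$ such that, for all $n$,
$$\sum_{\spc\in\mathcal S}|m_n(\spc)|\ \ge\ \frac{|n|-c_0}8.$$
\end{prop}

\begin{proof}
Form $M^\sharp_{p,q}$ from $M_{p,q}$ by fiber sums along $F$ and $F'$, as in Section \ref{sect:moment}. These manifolds are all fillings of
$$P=M^\sharp_{0,0}-\nu(T_-\cup T_+).$$
We use four classes in $H_2(P,\bdd P)$.
\begin{itemize}
\item By Lemma \ref{lemma:homology}, some class in $H_2(C,\bdd C)$ meets $T$ algebraically once and $F$ algebraically zero times. Represent its double by a surface missing $F\cup F'$. This gives a class $\Theta$ with boundary $m_-+m_+$.
\item For $n=0$, construct $\Xi$ from a surface in $C$. Since $J$ crosses $T$ once and $J^\flat$ misses it, this gives a class, still called $\Xi$, with boundary $\pm m_-$. Change its sign if necessary, so that the boundary is $m_-$.
\item Since $\ell$ is null-homologous in $C$, its copies on $\bdd\nu T_\pm$ bound surfaces $\Lambda_\pm$ in the two halves of $M$. These miss $F\cup F'$.
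\end{itemize}
The classes $\Theta+p\Lambda_-+q\Lambda_+$ and $\Xi+p\Lambda_-$ close up in $M^\sharp_{p,q}$ to classes $\Theta_{p,q}$ and $\Xi_{p,q}$. The first meets each of the two core tori once. The second meets the first core torus once and the second zero times. Put
$$\Gamma_{p,q}(x,y)=\sum_{\spt\ \text{admissible}}\SW(M^\sharp_{p,q},\spt)\,\exp\langle c_1(\spt),\,x\Theta_{p,q}+y\,\Xi_{p,q}\rangle.$$

We apply Taubes' product formula along essential tori (\cite[Theorem 1.1]{Ta2}; see also \cite{FS}). Write the invariants of a closed manifold $Z$ as an element $\mathcal{SW}_Z$ of the group ring of $H_2(Z)$, indexed by the duals of the classes $c_1$. The formula provides an invariant $\Psi$ of $P$ with the following property. If $Z$ is a filling of $P$ with $b^+>1$ whose core tori are rationally essential, and $t_\pm$ are the classes of these tori, then
$$(t_--t_-^{-1})(t_+-t_+^{-1})\,\mathcal{SW}_Z=\pm j_*\Psi,$$
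where $j:P\to Z$ is the inclusion.

In general $\Psi$ is a power series, defined using an auxiliary cohomology class. Here it is a finite element of $\zed[H_2(P)]$, independent of that class. Indeed, by the same formula it is the invariant of the closed manifold obtained by capping $P$ with two copies of the complement of a fiber in $E(1)$, and $H_2(P)$ injects into the homology of that manifold.

Admissibility depends only on the square of a class and on its restriction to the copies of $N$. Neither is changed by $j_*$ or by multiplication by $t_\pm$. So we may discard the inadmissible terms on both sides. Write what remains of $\Psi$ as $\sum_z\Psi_z\,z$, and define the finite sum
$$\psi(x,y,u,v)=\sum_z\Psi_z\exp\big(z\cdot(x\Theta+y\,\Xi+u\Lambda_-+v\Lambda_+)\big).$$
Its coefficients and frequencies are integers. The product formula becomes
\begin{equation}\label{eq:product}
4\sinh(x+y)\sinh(x)\,\Gamma_{p,q}(x,y)=\pm\psi\big(x,y,p(x+y),qx\big).
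\end{equation}

By (G1), and because $\#\mathcal N$ and $\#\mathcal D$ are $\pm1$, the number $\Gamma_{p,q}(0,0)$ is the sum in Lemma \ref{lemma:linear} up to sign. So for all integers $p$ and $q$,
$$\psi(x,0,px,qx)=\pm4(p+q)x^2+O(x^3).$$
It follows that the Taylor series of $\psi(x,0,u,v)$ has no constant or linear term, and that its quadratic term is $\pm4x(u+v)$. In particular, for every $n$,
\begin{equation}\label{eq:nonzero}
\psi_u(x,0,nx,-nx)=\pm4x+O(x^2),
\end{equation}
where the subscript denotes a partial derivative.

Now take $(p,q)=(n,-n)$. The class $\Theta_{n,-n}$ is represented in $E$, and $\pm\Xi_{n,-n}$ is a valid choice of the class $\Xi$ in Proposition \ref{prop:moment}. Group the admissible structures according to their restrictions to $E$. Since $\#\mathcal E=0$ for each $\spc$, we get $\Gamma_{n,-n}(x,0)=0$. We also get
$$\frac{\bdd\Gamma_{n,-n}}{\bdd y}(x,0)=\pm2\sum_{\spc\in\mathcal S}m_n(\spc)\,e^{x\langle c_1(\spc),\Theta_{n,-n}\rangle}.$$
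Differentiating \eqref{eq:product} with respect to $y$ at $y=0$ therefore gives
$$8\sinh^2(x)\sum_{\spc\in\mathcal S}m_n(\spc)\,e^{x\langle c_1(\spc),\Theta_{n,-n}\rangle}=\pm(\psi_y+n\,\psi_u)(x,0,nx,-nx).$$

Both sides are Laurent polynomials in $e^x$. Measure such a polynomial by the sum of the absolute values of its coefficients. The left side has size at most $8\sum|m_n(\spc)|$. The term $\psi_y(x,0,nx,-nx)$ has size at most $c_0=\sum_z|\Psi_z|\,|z\cdot\Xi|$, which does not depend on $n$. The term $\psi_u(x,0,nx,-nx)$ has integer coefficients and is nonzero by \eqref{eq:nonzero}, so it has size at least $1$. Hence $8\sum|m_n(\spc)|\ge|n|-c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) was proved in Section \ref{sect:examples}. Proposition \ref{prop:moment}, applied to $n$ and to $0$, gives
$$|m_n(\spc)|\le|I(W_n,\spc)|+|I(W_0,\spc)|+|m_0(\spc)|.$$
Sum over $\mathcal S$. The number $\|W_0\|$ is finite, and only finitely many $m_0(\spc)$ are nonzero. So by Proposition \ref{prop:growth} there is a constant $c_0'$ with
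$$\|W_n\|\ge\frac{|n|}8-c_0'$$
for all $n$. Parts (2) and (3) now follow from Proposition \ref{prop:invariant}.
\end{proof}

{\em Remark:} In \cite[Section 5]{GSc}, a twist along a torus is undone with the help of a Hopf pair. This uses a disk, bounded by the twisting curve, whose framing differs by one from the framing given by the torus. The disk makes the twist extend over the handles that lie below the torus. Here Lemma \ref{lemma:linear} shows that no nontrivial power of $\tau$ extends over $C$. The twist leaves the closed manifold unchanged only because of what lies above the torus.

\bigskip

We end with two questions.

\bigskip

{\em Question One:} By Cerf theory, $W_n$ becomes $2$-equivalent to an unlink after a distant unlink is added to its diagram. Is one unknot always enough? Are there handle structures on $S^4$ that need arbitrarily many?

\bigskip

{\em Question Two:} Is there a handle structure as in Corollary \ref{cor:main} with fewer than two $3$-handles? One with none would be a handle structure on the $4$-ball of the kind conjectured in \cite[Conjecture B]{Go}. Turned upside down, it would give a counterexample to Conjecture \ref{conj:R}. Our invariant does not apply to this case, since the double of a ball has no class of positive square.

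\end{document}
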